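\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\bpi}{\boldsymbol\pi}
\newcommand{\D}{\,\mathrm d}
\newcommand{\F}{\mathrm F}
\newcommand{\op}{\mathrm{op}}
\newcommand{\one}{\mathbf 1}
\newcommand{\acc}{\mathsf a}
\newcommand{\ESJD}{\mathsf{ESJD}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\var}{var}
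\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\title{Optimal scaling of Langevin and Hamiltonian Monte Carlo\\ beyond product measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gradient-based Markov chains are tuned by rules from the theory of optimal scaling. In dimension $d$, the Metropolis-adjusted Langevin algorithm (MALA) should need about $d^{1/3}$ iterations and accept $57.4\%$ of its proposals, and Hamiltonian Monte Carlo should accept $65.1\%$. These rules were derived for product measures, and their known extensions require special structure. For general targets with third-order derivative bounds, the best mixing time bound for MALA is $\widetilde O(d^{3/7})$.

We prove the three rules without independence. Under a Poincar\'e inequality and a bounded, Frobenius-Lipschitz Hessian, MALA mixes from a warm start in $\widetilde O(d^{1/3})$ iterations, and this exponent is optimal. With one more derivative, its log acceptance ratio is asymptotically Gaussian, which gives the $0.574$ rule. For targets in which each coordinate has bounded total interaction with the others, we prove the corresponding limit theorem for Hamiltonian Monte Carlo with splitting integrators of any order, which gives the $0.651$ rule. All three proofs extrapolate from the exact Hamiltonian flow through its discretization, a device taken from the recent analysis of algorithmic warm starts by Zhang, Altschuler, and Chewi.
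\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The Metropolis-adjusted Langevin algorithm (MALA) and Metropolized Hamiltonian Monte Carlo (MHMC) are the standard gradient-based methods for sampling from a density $\pi\propto e^{-V}$ on $\R^d$. Both propose a move by integrating Hamilton's equations numerically with a step size $h$. MALA takes one integration step and MHMC takes many. The move is accepted with probability $1\wedge e^{-\Delta}$, where $\Delta$ is the resulting error in the energy. A small step size makes progress expensive, and a large one causes rejections. Choosing between the two requires knowing the distribution of $\Delta$.

\paragraph{Predictions for product measures.}
Roberts and Rosenthal~\cite{RR98} determined this distribution for MALA when $\pi$ has i.i.d.\ coordinates. With proposal variance $h^2\asymp d^{-1/3}$, the error $\Delta$ is asymptotically Gaussian, the chain needs order $d^{1/3}$ iterations to move a coordinate by a constant, and it is most efficient at acceptance rate $0.574$. Beskos, Pillai, Roberts, Sanz-Serna, and Stuart~\cite{BPRSS13} found the scaling $h\asymp d^{-1/4}$ and the rate $0.651$ for MHMC. These numbers are useful because they do not depend on the target, so a program can aim for them by monitoring its own acceptance rate. The proofs, however, write $\Delta$ as a sum of $d$ independent terms.

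\paragraph{Weaker guarantees without independence.}
Some hypothesis must replace independence. On smooth, strongly log-concave targets, the worst-case mixing time of MALA from a warm start is $\widetilde\Theta(d^{1/2})$~\cite{CLA21,WSC22}. Chen and Gatmiry~\cite{CG23} proposed a natural hypothesis, that the Hessian is Lipschitz in the Frobenius norm. Under it they recovered the predicted exponent $1/4$ for MHMC. For MALA they obtained $3/7$, which falls short of the predicted $1/3$. The acceptance rules have been extended only to particular families of dependent targets (see \S\ref{ssec:related}). This leaves the following question.
\begin{center}
\emph{Do the $d^{1/3}$ law and the acceptance rates $0.574$ and $0.651$ follow from\\ derivative bounds and isoperimetry, with no product structure?}
\end{center}

\paragraph{Comparison with the exact flow.}
Our approach comes from a paper on a different problem. To compute warm starts for MHMC, Zhang, Altschuler, and Chewi~\cite{ZAC26} compare a discretization with an idealized chain that follows the exact Hamiltonian flow. The idealized chain preserves the target, so its trajectories enjoy Gaussian chaos bounds. They then bound a R\'enyi divergence by extrapolating the map between the two chains, in such a way that the first-order terms of two log-determinants cancel. We apply this extrapolation to the energy error. It gives an exact identity for the Laplace transform of $\Delta$ up to a second-order remainder. An upper bound on the remainder yields the mixing time, and a law of large numbers for it yields the acceptance rules.

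\subsection{Contributions}

Our first result lowers the exponent for MALA from $3/7$ to $1/3$. The latter cannot be improved, already for the standard Gaussian~\cite{CLA21}.

\begin{theorem}[Informal statement of Theorem~\ref{thm:mix}]
Suppose that $\pi$ satisfies a Poincar\'e inequality and that $\nabla^2V$ is bounded and Frobenius-Lipschitz. From a warm start, MALA reaches total variation error $\varepsilon$ in $d^{1/3}\operatorname{polylog}(d/\varepsilon)$ iterations.
\end{theorem}

The second result identifies the limiting acceptance probability. Its assumptions are invariant under rotations, and its constant is the tensor form of the one in~\cite{RR98}.

\begin{theorem}[Informal statement of Theorem~\ref{thm:mala}]
If $\nabla^3V$ is also Frobenius-Lipschitz and $h\asymp d^{-1/6}$, then the energy error of MALA at stationarity is asymptotically $\cN(\sigma^2/2,\sigma^2)$, where
\[
\sigma^2=\frac{h^6}{48}\,\E_\pi\bigl[5\,\norm{\nabla^3V}_\F^2+3\tr\bigl((\nabla^2V)^3\bigr)\bigr]\,.
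\]
In the limit, the expected squared jump distance is largest at acceptance rate $0.574$.
\end{theorem}

The third result treats trajectories of fixed length, under a stronger assumption on the derivatives.

\begin{theorem}[Informal statement of Theorem~\ref{thm:hmc}]
If $\pi$ satisfies a Poincar\'e inequality and each coordinate has bounded total interaction with the others, then the energy error of MHMC is asymptotically Gaussian, for splitting integrators of every order. In the non-degenerate case, the optimal acceptance rate is $0.651$ for the leapfrog integrator and $0.796$ for integrators of order four.
\end{theorem}

\begin{remark}[Examples]
Let $V(x)=\frac12\norm x^2+\sum_j\phi_j(\ip{a_j,x})$, where the $\phi_j$ are convex with uniformly bounded derivatives of orders two to four, and the Gram matrix $\mathsf G$ of the $a_j$ has bounded operator norm. The first two theorems apply, because $\norm{\sum_jc_ja_j^{\otimes k}}_\F^2\le\norm{\mathsf G}_\op^k\norm c^2$ by Schur's inequality for entrywise products. This covers Bayesian logistic regression with a dense design in the proportional regime. The third theorem covers finite-range lattice models and mean-field models with bounded derivatives and a uniform Poincar\'e inequality.
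\end{remark}

\begin{remark}[Scope]
As in~\cite{RR98,BPRSS13}, the acceptance rules optimize a limit over step sizes of the critical order. As in~\cite{BPRSS13}, efficiency is measured by the squared jump distance; we do not prove a diffusion limit. Our results concern these two algorithms. Other samplers have smaller query complexity~\cite{CCLZ26,Ope26}.
\end{remark}

\subsection{Related work}\label{ssec:related}

\paragraph{Optimal scaling.}
The theory began with random walk Metropolis~\cite{RGG97}, for which it has been extended to Gibbs random fields~\cite{BR00} and to a general class of dependent targets~\cite{YRR20}. For MALA, the extensions that we know treat a mean-field model~\cite{BPS04} and changes of measure from a product or Gaussian reference~\cite{BRS09,PST12}. For MHMC, the Gaussian law of the energy error was predicted in lattice field theory~\cite{GIKP90}, and a formal argument for general targets and integrators appears in~\cite{BBG14}. A recent unified derivation of scaling laws from Hamiltonian symmetries is given in~\cite{DSZ26}. For rough targets the exponents and the optimal rates can change, even with independent coordinates~\cite{VK21}.

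\paragraph{Non-asymptotic mixing.}
The closest result to Theorem~\ref{thm:mix} is the $d^{3/7}$ bound of~\cite{CG23}, which has the same derivative assumptions and also exploits approximate invariance along trajectories. The comparison of MALA with an exactly invariant process goes back at least to~\cite{CLA21}. For recent work on Metropolized kinetic chains, see~\cite{BR26}.

\paragraph{Nonlinear changes of measure.}
Our basic identity is a finite-dimensional relative of the Ramer--Kusuoka formula~\cite{UZ00}, which was brought to the analysis of samplers in~\cite{Zha25}. The passage from a quadratic expansion of likelihood ratios to a Gaussian limit is in the spirit of Le Cam's local asymptotic normality. From~\cite{ZAC26} we take the extrapolated map (proof of their Theorem~5.9), the chaos bound (their Lemma~3.2), and the use of a coarse estimate to unlock a refined one (their \S6.2).

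\section{Background}

\subsection{MALA and Metropolized HMC}

Let $H(x,p)=V(x)+\frac12\norm p^2$ and $\bpi=\pi\otimes\cN(0,I)\propto e^{-H}$. Unless stated otherwise, probabilities and expectations refer to $z=(x,p)\sim\bpi$. We write $\Phi_s(z)=(x_s,p_s)$ for the flow of $\dot x=p$, $\dot p=-\nabla V(x)$. It preserves volume and $H$, so $(x_s,p_s)\sim\bpi$ for every $s$.

A \emph{splitting integrator} $\psi_h$ is a fixed palindromic composition of drifts $(x,p)\mapsto(x+a_jhp,p)$ and kicks $(x,p)\mapsto(x,p-b_jh\nabla V(x))$. It has \emph{order} $\nu$ if $\psi_h-\Phi_h=O(h^{\nu+1})$ as $h\to0$ for all smooth potentials. The leapfrog integrator, of order two, is
\begin{equation}\label{eq:leap}
x'=x+hp-\frac{h^2}2\nabla V(x)\,,\qquad p'=p-\frac h2\bigl(\nabla V(x)+\nabla V(x')\bigr)\,.
\end{equation}
One iteration of MHMC with integration time $\tau\in h\mathbb N$ draws $p\sim\cN(0,I)$, computes $(x',p')=\Psi(x,p)$ with $\Psi=\psi_h^{\tau/h}$, and moves to $x'$ with probability $1\wedge e^{-\Delta}$, where
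\[
\Delta\coloneqq H\circ\Psi-H\,.
\]
MALA is the case of a single leapfrog step. Both chains are reversible for $\pi$. The \emph{lazy} version stays put with probability $\frac12$. We define
\[
\ESJD\coloneqq\E\bigl[\norm{x'-x}^2\,(1\wedge e^{-\Delta})\bigr]\,,\qquad \acc(\sigma)\coloneqq2\,\PP\bigl(\cN(0,1)>\sigma/2\bigr)\,.
\]
If $\Delta\sim\cN(\sigma^2/2,\sigma^2)$, then $\E[1\wedge e^{-\Delta}]=\acc(\sigma)$.

\subsection{Tensors and functional inequalities}

We write $A=\nabla^2V$, $T=\nabla^3V$, and $S=\nabla^4V$. Square brackets denote contraction. Thus $T[u]$ is a matrix for a vector $u$, and $T[B]$ is a vector for a matrix $B$. The Frobenius norm is $\norm\cdot_\F$, with inner product $\ip{\cdot,\cdot}$. For a vector field $u$, set $\dv_\pi u=\dv u-\ip{\nabla V,u}$. On tensors, $\dv_\pi$ acts in the last slot. The following is in force throughout.

\begin{assumption}\label{as:base}
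For some $0<\alpha\le\beta$, we have $\norm{A(x)}_\op\le\beta$ for all $x$, and $\var_\pi f\le\alpha^{-1}\E_\pi\norm{\nabla f}^2$ for all smooth $f$.
\end{assumption}

Convexity is not required. The Poincar\'e inequality implies that $\pi$ has exponential tails, which justifies all integrations by parts below.

\section{Main results: optimal scaling without independence}

\subsection{Formal statement of results}

\begin{assumption}[Frobenius-Lipschitz Hessian]\label{as:two}
$V\in C^3$ and $\norm{A(x)-A(y)}_\F\le\beta_2\norm{x-y}$ for all $x,y$.
\end{assumption}

Set $\bar\beta=\beta\vee\beta_2^{2/3}$ and $\bar\kappa=\bar\beta/\alpha$.

\begin{theorem}[Mixing of MALA]\label{thm:mix}
There are universal constants $c,C>0$ such that the following holds under Assumptions~\ref{as:base} and~\ref{as:two}. Let $1+\chi^2(\mu_0\,\|\,\pi)\le M_0$, let $0<\varepsilon\le\frac12$, and put
\[
L=C\log\frac{M_0\bar\kappa d}\varepsilon\,,\qquad h^2=\frac{c}{\bar\beta\,\bigl((dL)^{1/3}+L\bigr)}\,.
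\]
Then lazy MALA started from $\mu_0$ is within total variation distance $\varepsilon$ of $\pi$ after any
\[
N\ge C\bar\kappa\,\bigl((dL)^{1/3}+L\bigr)\log\frac{M_0}\varepsilon\qquad\text{iterations.}
\]
\end{theorem}

For $\alpha$-strongly convex $V$ with a known minimizer, \cite[Theorem~3.5]{ZAC26} provides a start with $M_0=e$ using $\widetilde O(\bar\kappa^{3/2}d^{1/4})$ gradient queries. The main ingredient of Theorem~\ref{thm:mix} is the next bound.

\begin{theorem}[Energy error of one leapfrog step]\label{thm:energy}
Under Assumptions~\ref{as:base} and~\ref{as:two}, there is a universal $c>0$ such that $\PP(\Delta>1)\le2e^{-L}$ whenever $L\ge2$ and $\bar\beta h^2\le c/((dL)^{1/3}+L)$.
\end{theorem}

The limit theorems concern a sequence of targets, one in each dimension. The targets need not be related to one another.

\begin{assumption}[Frobenius-Lipschitz third derivative]\label{as:three}
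$V\in C^4$ and $\norm{T(x)-T(y)}_\F\le\beta_3\norm{x-y}$ for all $x,y$.
\end{assumption}

\begin{theorem}[The $0.574$ rule]\label{thm:mala}
Suppose that Assumptions~\ref{as:base}, \ref{as:two}, and~\ref{as:three} hold with constants independent of $d$. Then
\[
K_d^2\coloneqq\frac1{48d}\,\E_\pi\bigl[5\norm T_\F^2+3\tr A^3\bigr]
\]
is bounded above and at least $\alpha^3/16$. If $K_dh^3\sqrt d\to\sigma\in(0,\infty)$, then for MALA,
\[
\Delta\Rightarrow\cN(\sigma^2/2,\sigma^2)\,,\qquad\E[1\wedge e^{-\Delta}]\to\acc(\sigma)\,,\qquad(K_d/d)^{2/3}\,\ESJD\to\sigma^{2/3}\acc(\sigma)\,.
\]
\end{theorem}

The function $\sigma^{2/3}\acc(\sigma)$ is the one maximized in~\cite{RR98}. At its maximizer, $\acc(\sigma)=0.574$ to three decimal places.

\subsection{Extension to Hamiltonian Monte Carlo}

For a tensor $U$ of order $k\ge1$, define
\[
\norm U_*\coloneqq\max_{j\le k}\,\max_i\sum_{i_1,\dots,i_k\,:\,i_j=i}|U_{i_1\cdots i_k}|\,.
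\]
For vectors this is the $\ell^\infty$ norm.

\begin{assumption}[Bounded interactions]\label{as:local}
$V\in C^{\nu+5}$ and $\norm{\nabla^kV(x)}_*\le B$ for all $x$ and $2\le k\le\nu+5$.
\end{assumption}

\begin{theorem}[The $0.651$ rule]\label{thm:hmc}
Fix $\tau>0$ and a splitting integrator of order $\nu\ge2$. Suppose that Assumptions~\ref{as:base} and~\ref{as:local} hold with constants independent of $d$. For each $d$, the limit
\[
\bar K_d^2\coloneqq\frac2d\,\lim_{h\to0}h^{-2\nu}\,\E\Delta
\]
exists, and it lies in $[0,(\log d)^{O(1)}]$ for large $d$. If $\liminf_d\bar K_d>0$ and $\bar K_dh^\nu\sqrt d\to\sigma\in(0,\infty)$, then for MHMC,
\[
\Delta\Rightarrow\cN(\sigma^2/2,\sigma^2)\,,\qquad\E[1\wedge e^{-\Delta}]\to\acc(\sigma)\,,\qquad\ESJD=\acc(\sigma)\,\E\norm{x_\tau-x}^2+o(d)\,.
\]
\end{theorem}

An iteration costs a fixed multiple of $\tau/h$ gradients. So when $\E\norm{x_\tau-x}^2\gtrsim d$, the limiting squared jump distance per gradient is proportional to $\sigma^{1/\nu}\acc(\sigma)$. At its maximizer, $\acc(\sigma)=0.651$ for $\nu=2$ and $0.796$ for $\nu=4$. Non-degeneracy conditions are needed even for product measures: for the standard Gaussian with $\tau=2\pi$, the exact flow is the identity.

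\subsection{Proof of the mixing guarantee using the energy bound}

Replacing $V(x)$ by $V(x/\lambda)$ and $h$ by $\lambda h$ does not change $\Delta$, $\bar\kappa$, or $K_dh^3$. In all proofs about MALA, we may therefore assume $\beta,\beta_2\le1$, and also $\beta_3\le1$ when Assumption~\ref{as:three} is used. Then
\begin{equation}\label{eq:tensor}
\norm{T[u]}_\F\le\norm u\,,\qquad\norm{T[B]}\le\norm B_\F\,,\qquad\norm A_\F^2\vee\norm T_\F^2\le d\,,
\end{equation}
and $\norm S_\F^2\le d$ under Assumption~\ref{as:three}. The following argument establishes a weak Poincar\'e inequality in the sense of~\cite{ALPW22}.

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
Scale so that $\bar\beta=1$. Let $0\le f\le b$, and set $\mathcal D=\E(f(x')-f(x))^2$ and $u(x)=\E[f(x')\mid x]$. Differentiating the Gaussian density gives
\[
\nabla u(x)=h^{-1}\bigl(I-\tfrac{h^2}2A(x)\bigr)\,\E\bigl[(f(x')-f(x))\,p\mid x\bigr]\,,
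\]
so $\E\norm{\nabla u}^2\le4\mathcal D/h^2$ by Bessel's inequality. Also $\E(f-u)^2\le\mathcal D$. Hence
\[
\var_\pi f\le2\var_\pi u+2\mathcal D\le\frac{10}{\alpha h^2}\,\mathcal D\,.
\]
The lazy kernel $P$ is positive semidefinite, so $\var_\pi f-\var_\pi Pf$ is at least its Dirichlet form. By Theorem~\ref{thm:energy}, this form satisfies
\[
\tfrac14\,\E\bigl[(1\wedge e^{-\Delta})(f(x')-f(x))^2\bigr]\ge\tfrac1{4e}\bigl(\mathcal D-2b^2e^{-L}\bigr)\,.
\]
Since $0\le Pf\le b$, we can iterate and obtain
\[
\var_\pi P^Nf\le b^2\Bigl(e^{-\alpha h^2N/110}+\frac{20e^{-L}}{\alpha h^2}\Bigr)\,.
\]
Let $f_0=\mathrm d\mu_0/\mathrm d\pi$, $b=M_0/\varepsilon$, and $f=f_0\wedge b$. The right side is at most $\varepsilon^2$ for the stated $L$ and $N$. Moreover $\E(f_0-f)\le\E f_0^2/(4b)\le\varepsilon/4$. Thus $\norm{P^Nf_0-1}_{L^1(\pi)}\le3\varepsilon/2$, and by reversibility $P^Nf_0$ is the density of $\mu_0P^N$.
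\end{proof}

\section{Technical overview and road map}

\subsection{Extrapolated maps (Section~\ref{sec:extra})}

Let $\Phi$ be the exact flow, $\Psi$ its discretization, and $\delta=\Psi-\Phi$. To first order, $\Delta=\ip{\nabla H,\delta}$. For MALA, the two factors have norms $\sqrt d$ and $h^3\sqrt d$, so Cauchy--Schwarz gives $h^3d$, whereas the truth is $h^3\sqrt d$. Independence supplies the missing cancellation for product measures.

We obtain it from a change of variables. The map $\Psi_t=\Phi+t\delta$ changes the energy by $t\Delta$, up to terms quadratic in $\delta$. Its Jacobian determinant equals one at $t=0$ and at $t=1$, so its log-determinant is quadratic in the Jacobian error $J=(\nabla\Phi)^{-1}\nabla\delta$. This leads to
\[
\E\,e^{-t\Delta-R_t}=1\,,\qquad R_t\approx\frac{t^2-t}2\,\bigl(\ip{\delta,\nabla^2H\,\delta}+\tr J^2\bigr)\,.
\]
Large negative $t$ gives the upper tail of $\Delta$, once we show that $R_t\lesssim t^2h^6d$.

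There is one obstacle. The off-diagonal blocks of $J$ have Frobenius norms of order $h^3\sqrt d$ and $h^2\sqrt d$, which only gives $\tr J^2\lesssim h^5d$. The same position error led~\cite{ZAC26} to add a correction step to their integrator, but we may not change MALA. Instead, we observe that the problematic term is a trapezoidal error for $s\mapsto\ip{A(x_0),A(x_s)}$. Polarization splits it into a squared increment of the Hessian and an increment of the scalar $\norm{A(x_s)}_\F^2$. The second part is small because the exact flow is stationary.

\subsection{Limit theorems (Section~\ref{sec:limit})}

If $R_t$ converges to the constant $(t^2-t)\sigma^2/2$, then the identity determines the limiting Laplace transform of $\Delta$, which is that of $\cN(\sigma^2/2,\sigma^2)$. So a central limit theorem for $\Delta$ reduces to a law of large numbers for $R_t$, and the Poincar\'e inequality can prove the latter. We must also check that atypical points contribute little to the identity. For MALA, a coarse bound of size $e^{O(d^{1/3})}$ is outweighed by a chaos tail of size $e^{-\sqrt d}$. For MHMC, we invert $\Psi_t$ on the typical set.

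\section{Analysis of extrapolated maps}\label{sec:extra}

\subsection{The extrapolation identity}

Let $\Phi=\Phi_\tau$ and $\Psi=\psi_h^{\tau/h}$. Both have Jacobian determinant one. With $\delta$, $J$, and $\Psi_t$ as above, define, wherever $\det(I+tJ)>0$,
\[
R_t\coloneqq H\circ\Psi_t-H-t\Delta-\log\det(I+tJ)\,,\qquad\Lambda_t\coloneqq e^{-t\Delta-R_t}\,.
\]
Let $\mathsf B(u)=H(\Phi+u)-H(\Phi)-\ip{\nabla H(\Phi),u}$. Since $H\circ\Phi=H$, the linear terms cancel and
\begin{equation}\label{eq:R}
R_t=\mathsf B(t\delta)-t\,\mathsf B(\delta)-\log\det(I+tJ)\,.
\end{equation}

\begin{lemma}[Extrapolation identity]\label{lem:id}
If $\Psi_t$ is injective on a Borel set $G$, and $\det(I+tJ)>0$ on $G$, then $\E[\Lambda_t\one_G]=\bpi(\Psi_t(G))$.
\end{lemma}

\begin{lemma}[Gaussian limit criterion]\label{lem:clt}
Let $G_d$ be sets with $\bpi(G_d)\to1$. Suppose that for every $t\in\R$, as $d\to\infty$:
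\begin{enumerate}
\item[(i)] $\sup_{G_d}|R_t|$ stays bounded;
\item[(ii)] $R_t\one_{G_d}\to(t^2-t)\sigma^2/2$ in probability;
\item[(iii)] $\E[\Lambda_t\one_{G_d}]\to1$.
\end{enumerate}
Then $\Delta\Rightarrow\cN(\sigma^2/2,\sigma^2)$, and hence $\E[1\wedge e^{-\Delta}]\to\acc(\sigma)$.
\end{lemma}

\subsection{Remainder bounds for MALA}

Now let $\tau=h$ and let $\Psi$ be~\eqref{eq:leap}. Write $g_s=\nabla V(x_s)$ and $A_s=A(x_s)$. Dots denote derivatives in $s$, so that $\dot g=Ap$, $\ddot g=T[p,p]-A\nabla V$, and $\dot A=T[p]$ along the flow. Define
\[
\rho\coloneqq\norm p+\norm{\nabla V(x)}+\sqrt d\,,\qquad W\coloneqq h^6\rho^2+h^5\int_0^h\norm{\ddot g_s}^2\D s+h^4\int_0^h|\ip{A_s,\dot A_s}|\D s\,.
\]

\begin{prop}[Coarse and refined remainder bounds]\label{prop:rem}
Let $\beta,\beta_2\le1$ and $(1+|t|)h^2\le c$, for a small universal $c$. Then $\E\Lambda_t=1$, and
\[
|R_t|\lesssim(1+t^2)\min\{h^4\rho^2,W\}\,,\qquad\norm W_{L^q}\lesssim h^6(d+q^2)+h^4q\quad\text{for all }q\ge1\,.
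\]
\end{prop}

\subsection{Proofs}

\begin{proof}[Proof of Lemma~\ref{lem:id}]
We have $\det\nabla\Psi_t=\det(I+tJ)$, so $\Lambda_te^{-H}=e^{-H\circ\Psi_t}\det\nabla\Psi_t$. Change variables.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:clt}]
By (i) and (iii) at $2t$, the variables $e^{-t\Delta}\one_{G_d}$ are bounded in $L^2$ for large $d$. By (i), (ii), and Cauchy--Schwarz, we may therefore replace $R_t$ by its limit in (iii). This gives $\E[e^{-t\Delta}\one_{G_d}]\to e^{(t^2-t)\sigma^2/2}$ for every $t$. Convergence of Laplace transforms implies the claimed limit for the law of $\Delta$ given $G_d$, and $\bpi(G_d)\to1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rem}]
We write $O_\op(r)$ and $O_\F(r)$ for matrices whose respective norms are $O(r)$. An $O_\op(r)$ matrix is $O_\F(r\rho)$. The trapezoidal error of a function on $[0,h]$ is
\[
\cT(f)\coloneqq\frac h2(f_0+f_h)-\int_0^hf_s\D s=\int_0^h\Bigl(s-\frac h2\Bigr)\dot f_s\D s=\frac12\int_0^hs(h-s)\ddot f_s\D s\,,
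\]
where each formula is used when the derivative exists.

\textbf{Step 1: the strong error.} For $s\le h$, Gr\"onwall's inequality gives $\norm{p_s}+\norm{g_s}\lesssim\rho$. Therefore $\norm{g_s-g_0}+\norm{A_s-A_0}_\F\lesssim h\rho$. The components of $\delta=(\delta^x,\delta^p)$ are
\begin{equation}\label{eq:delta}
\delta^x=\int_0^h(h-s)(g_s-g_0)\D s\,,\qquad\delta^p=-\cT(g)-\frac h2\bigl(\nabla V(x')-g_h\bigr)\,.
\end{equation}
Thus $\norm{\delta^x}\lesssim h^3\rho$, and the last term in $\delta^p$ is $O(h^4\rho)$. The two integral formulas for $\cT(g)$ give $\norm\delta^2\lesssim\min\{h^4\rho^2,W\}$. Since $|\mathsf B(u)|\le\frac12\norm u^2$, the first two terms of~\eqref{eq:R} obey the claimed bound.

\textbf{Step 2: the Jacobian error.} The matrices $X_s=\partial_xx_s$ and $Y_s=\partial_px_s$ solve
\[
X_s=I-\int_0^s(s-r)A_rX_r\D r\,,\qquad Y_s=sI-\int_0^s(s-r)A_rY_r\D r\,.
\]
Hence $X_s=I+O_\op(h^2)$ and $Y_s=sI+O_\op(h^3)$, and more precisely $X_s=I-\frac{s^2}2A_0+O_\F(h^3\rho)$. Put $A'=A(x')$, so that $\norm{A'-A_h}_\F\le\norm{\delta^x}\lesssim h^3\rho$. Differentiating~\eqref{eq:delta},
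\begin{equation}\label{eq:blocks}
\begin{aligned}
\partial_x\delta^x&=\int_0^h(h-s)(A_sX_s-A_0)\D s=\int_0^h(h-s)(A_s-A_0)\D s+O_\F(h^4\rho)\,,\\
\partial_p\delta^x&=\int_0^h(h-s)A_sY_s\D s=\frac{h^3}6A_0+O_\F(h^4\rho)\,,\\
\partial_x\delta^p&=\int_0^hA_sX_s\D s-\frac h2\Bigl(A_0+A'-\frac{h^2}2A'A_0\Bigr)=-\cT(A)+\frac{h^3}{12}A_0^2+O_\F(h^4\rho)\,,\\
\partial_p\delta^p&=\int_0^hA_sY_s\D s-\frac{h^2}2A'=\int_0^hs(A_s-A_h)\D s+O_\F(h^4\rho)\,.
\end{aligned}
\end{equation}
Let a tilde denote conjugation by $\operatorname{diag}(I,hI)$. This divides the upper right block by $h$ and multiplies the lower left block by $h$. The exact formulas in~\eqref{eq:blocks} show that $\widetilde{\nabla\delta}=O_\op(h^2)$. Also $\widetilde{\nabla\Phi}=\bigl(\begin{smallmatrix}I&I\\0&I\end{smallmatrix}\bigr)+O_\op(h^2)$, so
\begin{equation}\label{eq:J}
\widetilde J=\Bigl[\begin{pmatrix}I&-I\\0&I\end{pmatrix}+O_\op(h^2)\Bigr]\widetilde{\nabla\delta}=J_0+J_1\,,\qquad J_0\coloneqq\frac{h^2}6\begin{pmatrix}0&A_0\\0&0\end{pmatrix}\,,
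\end{equation}
where $\norm{J_1}_\op\lesssim h^2$ and $\norm{J_1}_\F\lesssim h^3\rho$. The first block column of $\widetilde{\nabla\delta}$ is $O_\F(h^3\rho)$. Hence the lower left block of $J_1$ is
\begin{equation}\label{eq:J21}
(J_1)_{21}=-h\,\cT(A)+\frac{h^4}{12}A_0^2+O_\F(h^5\rho)\,.
\end{equation}
In the coordinates $(x,hp)$, the map $t\,\delta\circ\Phi^{-1}$ is Lipschitz with constant $O(|t|h^2)\le\frac12$. So $\Psi_t$ is a bijection with positive Jacobian, and Lemma~\ref{lem:id} gives $\E\Lambda_t=1$.

\textbf{Step 3: the log-determinant.} For $k\ge3$, expand $\tr(J_0+J_1)^k$ into words. A word with at most one $J_1$ has zero trace, since it has two cyclically adjacent factors $J_0$ and $J_0^2=0$. Bounding two factors $J_1$ in Frobenius norm in every other word gives $|\tr J^k|\le(Ch^2)^{k-2}\norm{J_1}_\F^2$. Now subtract $t\log\det(I+J)=0$ from the power series of $\log\det(I+tJ)$. The linear terms cancel, leaving
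\begin{equation}\label{eq:logdet}
-\log\det(I+tJ)=\frac{t^2-t}2\tr J^2+O\bigl((1+|t|^3)\,h^8\rho^2\bigr)\,.
\end{equation}
The error is $O((1+t^2)h^6\rho^2)$, and $|\tr J^2|\lesssim h^4d$. This proves the coarse bound.

For the refined bound, write $\tr J^2=\tr J_1^2+\frac{h^2}3\tr\bigl(A_0(J_1)_{21}\bigr)$. Insert~\eqref{eq:J21} and use $2\ip{A_0,A_s}=\norm{A_0}_\F^2+\norm{A_s}_\F^2-\norm{A_s-A_0}_\F^2$. Since $\cT$ annihilates constants,
\begin{equation}\label{eq:trJ}
\tr J^2=\tr J_1^2+\frac{h^6}{36}\tr A_0^3+\frac{h^3}6\,\cT\bigl(\norm{A_\cdot-A_0}_\F^2\bigr)-\frac{h^3}6\,\cT\bigl(\norm{A_\cdot}_\F^2\bigr)+O(h^7\rho^2)\,.
\end{equation}
The first three terms are $O(h^6\rho^2)$. The fourth is $O(h^4\int_0^h|\ip{A_s,\dot A_s}|\D s)$. Hence $|\tr J^2|\lesssim W$.

\textbf{Step 4: moments.} For each $s$, the momentum $p_s$ is standard Gaussian and independent of $x_s$. Lemma~\ref{lem:help}(a,b) gives $\norm\rho_{L^{2q}}^2\lesssim d+q$ and $\norm{\ddot g_s}_{L^{2q}}^2\lesssim d+q^2$. Next, $\ip{A,\dot A}=\ip{T[A],p}$ and $\norm{T[A]}\le\sqrt d$, so this variable has $L^q$ norm $O(\sqrt{dq})$. Minkowski's inequality and $h^5\sqrt{dq}\le h^6d+h^4q$ finish the proof.
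\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
Scale so that $\bar\beta=1$. Each of $h^6d$, $h^6L^2$, and $h^4L$ is at most $c/L$. By Markov's inequality with $q=L$, the event $G=\{W\le Cc/L\}$ has probability at least $1-e^{-L}$. Take $t=-2L$. For small $c$, Proposition~\ref{prop:rem} applies and gives $|R_t|\le L$ on $G$. Therefore $1=\E\Lambda_t\ge e^{2L-L}\,\PP(\{\Delta>1\}\cap G)$.
\end{proof}

\section{Limit theorems}\label{sec:limit}

In this section, constants may depend on $t$, $\sigma$, and the constants in the assumptions, but not on $d$.

\subsection{A law of large numbers for MALA}

We keep the normalization $\beta,\beta_2,\beta_3\le1$.

\begin{prop}[Expansion of the remainder]\label{prop:exp}
Under the assumptions of Theorem~\ref{thm:mala}, if $h\asymp d^{-1/6}$, then for each $t$,
\[
R_t-\frac{t^2-t}2\,h^6\Bigl(\frac{\ip{p_h,A_h^3p_h}}{36}+\frac{\norm{\ddot g_0}^2}{144}+\frac{\norm{\dot A_0}_\F^2}{12}+\frac{\tr A_0^3}{36}\Bigr)\to0\quad\text{in probability.}
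\]
\end{prop}

\begin{prop}[Concentration]\label{prop:lln}
Let $\theta=\E\norm T_\F^2$ and $\vartheta=\E\tr A^3$. Under the assumptions of Theorem~\ref{thm:mala}, $\theta+\vartheta\ge\alpha^3d$. Up to errors that are $o(d)$ in probability,
\[
\ip{p,A^3p}\approx\vartheta\,,\qquad\tr A^3\approx\vartheta\,,\qquad\norm{\dot A_0}_\F^2\approx\theta\,,\qquad\norm{\ddot g_0}^2\approx3\theta+\vartheta\,.
\]
\end{prop}

\subsection{Global error expansion for MHMC}

Let $M(z)=2+\norm p_\infty+\norm{\nabla V(x)}_\infty$. The classical expansion of the global error~\cite[\S II.8]{HNW93} holds uniformly in the dimension in the following sense.

\begin{lemma}[Global error]\label{lem:global}
Under Assumption~\ref{as:local}, there is a $C^2$ map $\bar\delta$, not depending on $h$, such that for $j=0,1,2$, all $z$, and all $h\le1$ with $\tau\in h\mathbb N$,
\[
\norm{\nabla^j\bar\delta}_*\le CM^C\,,\qquad\norm{\nabla^j(\delta-h^\nu\bar\delta)}_*\le Ch^{\nu+1}M^C\,.
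\]
Moreover, $\norm{\nabla^j\Phi^{\pm1}}_*\le C$ for $j=1,2$.
\end{lemma}

\subsection{Proofs}

In the first two proofs we use
\[
w\coloneqq\dv_\pi A=T[I]-A\nabla V\,,\qquad\Gamma\coloneqq\dv_\pi T=S[I]-T[\nabla V]\,.
\]
By~\eqref{eq:tensor}, $\norm w\le\rho$. By Lemma~\ref{lem:help}(c), $\E\norm\Gamma_\F^2\le\E[\norm T_\F^2+\norm S_\F^2]\le2d$. For a tensor $U$, let $I_k(U)$ denote the contraction of $k$ of its slots with the $k$-th Hermite tensor of $p$. Given $x$, these are centered, orthogonal for different $k$, and satisfy $\E\norm{I_k(U)}_\F^2\le k!\,\norm U_\F^2$. Differentiating along the flow gives
\begin{equation}\label{eq:chaos}
\ddot g=I_2(T)+w\,,\qquad\ddot A=I_2(S)+\Gamma\,,\qquad\dddot g=I_3(S)+(3\Gamma-A^2)\,p\,.
\end{equation}

\subsubsection{Proof of Proposition~\ref{prop:exp}}

Write $O_2(r)$ for a random vector or matrix whose Euclidean or Frobenius norm is $O(r)$ in $L^2$. By~\eqref{eq:chaos} and stationarity, $\dot g_s$, $\ddot g_s$, $\dddot g_s$, $\dot A_s$, and $\ddot A_s$ are all $O_2(\sqrt d)$, uniformly in $s$. So is $\rho$. Note that $h^3\sqrt d\asymp1$.

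\textbf{Step 1: the energy terms.} Taylor's formula in~\eqref{eq:delta} gives
\[
\delta^x=v+O_2(h)\,,\quad\text{where }v\coloneqq\frac{h^3}6A_hp_h\,,\qquad\text{and}\qquad\delta^p=-\frac{h^3}{12}\ddot g_0+O_2(h)\,.
\]
Both leading terms are $O_2(1)$. Since $\norm{\nabla\mathsf B(u)}\le\norm u$, up to an error tending to zero in probability,
\begin{equation}\label{eq:Bt}
\mathsf B(t\delta)\approx\frac{t^2h^6}{288}\norm{\ddot g_0}^2+\int_0^t(t-r)\,\ip{v,A(x_h+rv)\,v}\D r\,.
\end{equation}
The vector $v$ has norm of order one, so continuity alone does not allow us to replace $A(x_h+rv)$ by $A_h$. We use that $v$ is Gaussian. Condition on $x_h$, and write $v=Up_h$ with $U=\frac{h^3}6A_h$, so that $\norm U_\op\lesssim d^{-1/2}$. Then
\[
\ip{v,(A(x_h+rv)-A_h)\,v}=\ip{p_h,u(p_h)}\,,\qquad u\coloneqq U\bigl(A(x_h+rv)-A_h\bigr)v\,.
\]
For $|r|\le|t|$, we have $\norm u\lesssim d^{-1/2}\norm v^2$ and
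\[
\norm{\nabla u}_\F=\bigl\lVert U\bigl(A(x_h+rv)-A_h+rT(x_h+rv)[v]\bigr)U\bigr\rVert_\F\lesssim\norm v/d\,.
\]
In particular $|\dv u|\lesssim d^{-1/2}\norm v$. Lemma~\ref{lem:help}(c) for the standard Gaussian now shows that $\ip{p_h,u}$ is $O(d^{-1/2})$ in $L^2$. The integral in~\eqref{eq:Bt} is therefore $\frac{t^2h^6}{72}\ip{p_h,A_h^3p_h}+o(1)$ in probability. Applying this at $t$ and at $1$ gives the first two terms in the proposition.

\textbf{Step 2: the Jacobian terms.} Now $\cT(A)=O_2(h^3\sqrt d)$. By~\eqref{eq:blocks} and~\eqref{eq:J}, the blocks of $J_1$ are
\[
J_1=\begin{pmatrix}\frac{h^3}6\dot A_0+O_2(h)&O_2(1)\\[2pt]O_2(h)&-\frac{h^3}6\dot A_0+O_2(h)\end{pmatrix}\,.
\]
Hence $\tr J_1^2=\frac{h^6}{18}\norm{\dot A_0}_\F^2+O(h)$ in $L^1$. Next, $\norm{A_s-A_0}_\F^2=s^2\norm{\dot A_0}_\F^2+O(h^3d)$ in $L^1$, and $\cT(s^2)=h^3/6$. So the third term of~\eqref{eq:trJ} is $\frac{h^6}{36}\norm{\dot A_0}_\F^2+O(h)$ in $L^1$. The fourth term is $O(h^5\sqrt d)$ in $L^1$, by Step~4 of the proof of Proposition~\ref{prop:rem}. Thus
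\[
\tr J^2=h^6\Bigl(\frac1{12}\norm{\dot A_0}_\F^2+\frac1{36}\tr A_0^3\Bigr)+o(1)\quad\text{in }L^1\,.
\]
Substituting into~\eqref{eq:logdet} and~\eqref{eq:R} completes the proof. \qed

\subsubsection{Proof of Proposition~\ref{prop:lln}}

\textbf{Step 1: averaging over the momentum.} Fix $x$. Let $T_k=T[e_k]$ and $\Sigma_{kl}=\ip{T_k,T_l}$. By~\eqref{eq:tensor}, $0\preceq\Sigma\preceq I$, and by symmetry $\Sigma=\sum_kT_k^2$. The quadratic forms $\ip{p,A^3p}$ and $\norm{\dot A_0}_\F^2=\ip{p,\Sigma p}$ have means $\tr A^3$ and $\norm T_\F^2$, and variances at most $2d$. By~\eqref{eq:chaos} and the product formula for Hermite polynomials,
\[
\norm{\ddot g_0}^2=I_4\Bigl(\sum_kT_k\otimes T_k\Bigr)+I_2\bigl(4\Sigma+2T[w]\bigr)+2\norm T_\F^2+\norm w^2\,.
\]
Here $\norm{\sum_kT_k\otimes T_k}_\F^2=\norm\Sigma_\F^2\le d$ and $\norm{T[w]}_\F\le\norm w$. So the first two terms are $O(\sqrt d)$ in $L^2(\bpi)$.

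\textbf{Step 2: averaging over the position.} The functions $\tr A^3$ and $\norm T_\F^2$ are $O(\sqrt d)$-Lipschitz. By the Poincar\'e inequality, their variances are $O(d)$. It remains to show that
\[
Z\coloneqq d^{-1}\bigl(\norm w^2-\norm T_\F^2-\tr A^3\bigr)\to0\quad\text{in probability.}
\]
We have $\nabla w=\Gamma-A^2$, and the product rule gives
\[
\dv_\pi(Aw)=\norm w^2+\ip{A,\Gamma}-\tr A^3\,,\qquad\dv_\pi(T[A])=\ip{\Gamma,A}+\norm T_\F^2\,.
\]
Therefore $Z=d^{-1}\dv_\pi u$, where $u=Aw-T[A]$ satisfies $\norm u\le2\rho$. Also $\norm{\nabla Z}\lesssim d^{-1}(\rho\norm{\Gamma-A^2}_\F+\sqrt d)$. Integrating by parts,
\[
\E[Z\tanh Z]\le d^{-1}\,\E\bigl[\norm u\,\norm{\nabla Z}\bigr]\lesssim d^{-2}\,\E\bigl[\rho^2\norm{\Gamma-A^2}_\F+\rho\sqrt d\bigr]\lesssim d^{-1/2}\,,
\]
which proves the claim.

\textbf{Step 3: the lower bound.} Since $\E Z=0$, we have $\theta+\vartheta=\E\norm w^2$. Let $y=x-\E x$, so that $\E\norm y^2\le d/\alpha$. Integration by parts gives $\E\ip{\nabla V,y}=d$ and $\E\ip{w,y}=-\E\tr A=-\E\norm{\nabla V}^2$. Applying Cauchy--Schwarz to these two identities gives $\E\norm{\nabla V}^2\ge\alpha d$ and then $\E\norm w^2\ge\alpha^3d$. \qed

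\subsubsection{Proof of Theorem~\ref{thm:mala}}

We have $48dK_d^2=5\theta+3\vartheta$. By~\eqref{eq:tensor} and Proposition~\ref{prop:lln}, this lies between $3\alpha^3d$ and $8d$. In particular $h\asymp d^{-1/6}$. Since
\[
\frac\vartheta{36}+\frac{3\theta+\vartheta}{144}+\frac\theta{12}+\frac\vartheta{36}=\frac{5\theta+3\vartheta}{48}\,,
\]
Propositions~\ref{prop:exp} and~\ref{prop:lln} show that $R_t\to(t^2-t)\sigma^2/2$ in probability. This is condition (ii) of Lemma~\ref{lem:clt}.

Apply Proposition~\ref{prop:rem} with $q=\sqrt d$. For a large constant $C$, the set $G_d=\{W\le C\}$ has probability at least $1-e^{-\sqrt d}$. The refined bound gives condition (i) on this set. For condition (iii) we use the coarse bound. Since $\Lambda_t^2=\Lambda_{4t}^{1/2}e^{R_{4t}/2-2R_t}$, Cauchy--Schwarz and Lemma~\ref{lem:help}(a) give, for large $d$,
\[
\E\Lambda_t^2\le\bigl(\E\,e^{Ch^4\rho^2}\bigr)^{1/2}\le e^{C'h^4d}\le e^{C''d^{1/3}}\,.
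\]
Thus $\E[\Lambda_t\one_{G_d^c}]^2\le e^{C''d^{1/3}-\sqrt d}\to0$. As $\E\Lambda_t=1$, condition (iii) holds, and Lemma~\ref{lem:clt} gives the first two limits.

Finally, $\norm{x'-x}^2/(h^2d)=\norm{p-\frac h2\nabla V}^2/d\to1$ in $L^1$. Hence $\ESJD/(h^2d)\to\acc(\sigma)$, which is the third limit. \qed

\subsubsection{Proof of Lemma~\ref{lem:global}}

The norm $\norm\cdot_*$ has three properties that follow directly from its definition. Contracting one slot of $U$ with one slot of $U'$ gives a tensor of norm at most $\norm U_*\norm{U'}_*$, provided that the result is not a scalar. Taking a partial trace with a non-scalar result does not increase the norm. A matrix on $\R^{2d}$ satisfies $|\tr U|\le2d\norm U_*$, and $\norm U_\op\le\norm U_*$ by Schur's test.

Consider triples $\zeta=(z,Y,Z)$ consisting of a vector, a matrix, and a $3$-tensor, normed by the largest of the three norms $\norm\cdot_*$. Lift a map $f$ on $\R^{2d}$ to
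\[
\hat f(\zeta)=\bigl(f(z),\ \nabla f(z)Y,\ \nabla f(z)Z+\nabla^2f(z)[Y,Y]\bigr)\,.
\]
Lifting is linear and respects composition, and $\hat f(\zeta_0)=(f,\nabla f,\nabla^2f)(z)$ for $\zeta_0=(z,I,0)$. Let $F_1=(p,0)$ and $F_2=(0,-\nabla V)$. Then $\hat\Phi_s$ is the flow of $\hat F_1+\hat F_2$, and $\hat\psi_h$ is a composition of maps $\mathrm{id}+a_jh\hat F_1$ and $\mathrm{id}+b_jh\hat F_2$.

By the contraction property and Gr\"onwall's inequality, along the exact and numerical trajectories from $\zeta_0$, the components $Y,Z$ stay bounded by a constant and $M$ stays bounded by $CM(z)$. The same holds backward in time, which proves the last assertion of the lemma. Wherever $Y,Z$ are bounded, $\norm{\hat F_i}\le CM$, and the derivatives of $\hat F_i$ of orders $1$ to $\nu+2$ are bounded by a constant. Consequently the first two derivatives of $\hat\Phi_s$ are bounded there for $s\le\tau$.

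The Taylor coefficients in $h$ of $\psi_h-\Phi_h$ vanish identically up to order $\nu$, and so do their lifts. Taylor's theorem therefore gives
\[
\hat\psi_h-\hat\Phi_h=h^{\nu+1}\hat e+O(h^{\nu+2}M^C)\,,\qquad\norm{\hat e}+\norm{\nabla\hat e}\le CM^C\,.
\]
With $\zeta_k=\hat\psi_h^k(\zeta_0)$, telescope the global error as
\[
\hat\Psi(\zeta_0)-\hat\Phi(\zeta_0)=\sum_{k<\tau/h}\Bigl(\hat\Phi_{\tau-(k+1)h}(\hat\psi_h\zeta_k)-\hat\Phi_{\tau-(k+1)h}(\hat\Phi_h\zeta_k)\Bigr)\,.
\]
Each summand is $O(h^{\nu+1}M^C)$. The same argument at time $kh$ shows that $\zeta_k-\hat\Phi_{kh}\zeta_0=O(h^\nu M^C)$. Now linearize each summand, replace $\zeta_k$ by $\hat\Phi_{kh}\zeta_0$, and replace the Riemann sum by its integral. The global error becomes
\[
h^\nu\int_0^\tau\nabla\hat\Phi_{\tau-s}(\hat\Phi_s\zeta_0)\;\hat e(\hat\Phi_s\zeta_0)\D s+O(h^{\nu+1}M^C)\,.
\]
The integral has norm at most $CM^C$. It is the locally uniform limit of $h^{-\nu}(\delta,\nabla\delta,\nabla^2\delta)$, so it has the form $(\bar\delta,\nabla\bar\delta,\nabla^2\bar\delta)$. \qed

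\subsubsection{Proof of Theorem~\ref{thm:hmc}}

Let $\ell=\log d$. By Lemma~\ref{lem:help}(a) after rescaling, the coordinates of $p$ and $\nabla V$ are uniformly sub-Gaussian. Hence $\E M^k\le C_k\ell^{k/2}$ for $d\ge2$, and $\PP(M\le\ell)\to1$. Define
\[
\bar J=(\nabla\Phi)^{-1}\nabla\bar\delta\,,\qquad Q=\ip{\bar\delta,\nabla^2H(\Phi)\,\bar\delta}+\tr\bar J^2\,.
\]
Lemma~\ref{lem:global} and the three properties of $\norm\cdot_*$ give $|Q|\le CdM^C$ and $\norm{\nabla Q}_\infty\le CM^C$. The measure $\bpi$ satisfies the Poincar\'e inequality with constant $1\vee\alpha^{-1}$, so $\var Q\le d\ell^C$ for large $d$.

\textbf{Step 1: the constant.} Fix $d$ and let $h\to0$. All errors in this step are bounded by powers of $M$, and so are integrable. We have $\Delta=\ip{\nabla H(\Phi),\delta}+\mathsf B(\delta)$. Since $\Phi$ preserves $\bpi$, integration by parts gives $\E\ip{\nabla H(\Phi),\delta}=\E\tr J$. Expanding $\det(I+J)=1$ gives $\tr J=\frac12\tr J^2+O(h^{3\nu})$. Thus $\E\Delta=\frac12h^{2\nu}\E Q+O(h^{2\nu+1})$, and $\bar K_d^2=\E Q/d\le\ell^C$. This is non-negative because $\E e^{-\Delta}=1$ forces $\E\Delta\ge0$.

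\textbf{Step 2: the remainder on a typical set.} Now let $d\to\infty$ as in the theorem, so that $h^\nu\lesssim d^{-1/2}$ and $h^{2\nu}\E Q\to\sigma^2$. Define
\[
G^{(r)}=\bigl\{M\le r\ell\,,\ |Q-\E Q|\le rd^{3/4}\bigr\}\,.
\]
Chebyshev's inequality gives $\bpi(G^{(1)})\to1$. On $\{M\le3\ell\}$, Lemma~\ref{lem:global} bounds $\norm\delta_\infty$, $\norm{\nabla\delta}_*$, and $\norm J_*$ by $\epsilon\coloneqq d^{-1/2}\ell^C$. Moreover,
\[
\bigl|\mathsf B(u)-\tfrac12\ip{u,\nabla^2H(\Phi)u}\bigr|\le Cd\norm u_\infty^3\,,\qquad|\tr J^k|\le2d\norm J_*^k\,.
\]
Using $\log\det(I+J)=0$ in~\eqref{eq:R} as before, we find that uniformly on $G^{(2)}$,
\[
R_t=\frac{t^2-t}2\,h^{2\nu}Q+O\bigl(d\epsilon^3+dh^{2\nu+1}\ell^C\bigr)=\frac{t^2-t}2\,\sigma^2+o(1)\,.
\]
This gives conditions (i) and (ii) of Lemma~\ref{lem:clt} with $G_d=G^{(2)}$.

\textbf{Step 3: inverting the extrapolated map.} Let $\eta=\Phi^{-1}\circ\Psi_t-\mathrm{id}$. The first two derivatives of $\Phi^{-1}$ are bounded in $\norm\cdot_*$. So on $\{M\le3\ell\}$ we have $\norm\eta_\infty\vee\norm{\nabla\eta}_*\le C\epsilon$. The function $M$ is $C$-Lipschitz in $\ell^\infty$. Hence, for large $d$, the unit $\ell^\infty$ ball around any point of $G^{(2)}$ lies in $\{M\le3\ell\}$, and $\eta$ is a contraction on that ball.

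Two points of $G^{(2)}$ with the same image under $\Psi_t$ are at distance at most $2C\epsilon<1$, so they coincide. Thus $\Psi_t$ is injective on $G^{(2)}$. Given $u\in G^{(1)}$, the map $z\mapsto u-\eta(z)$ sends the unit ball around $u$ into itself and has a fixed point $z$. This point satisfies $\Psi_t(z)=\Phi(u)$ and $\norm{z-u}_\infty\le C\epsilon$. It follows that $M(z)\le2\ell$ and $|Q(z)-Q(u)|\le d\ell^C\epsilon\le d^{3/4}$, so $z\in G^{(2)}$. By Lemma~\ref{lem:id},
\[
1\ge\E[\Lambda_t\one_{G^{(2)}}]=\bpi\bigl(\Psi_t(G^{(2)})\bigr)\ge\bpi\bigl(\Phi(G^{(1)})\bigr)=\bpi(G^{(1)})\to1\,.
\]
This is condition (iii), and Lemma~\ref{lem:clt} gives the first two limits.

\textbf{Step 4: the jump distance.} The function $\norm{x_\tau-x}$ of $z$ is $C$-Lipschitz, so its variance is $O(1)$. Its second moment is at most $\tau^2d$ by stationarity. Also $\norm{x'-x_\tau}\le C\sqrt d\,h^\nu M^C$. Hence $\norm{x'-x}^2=\E\norm{x_\tau-x}^2+o(d)$ in $L^1$. Multiplying by $1\wedge e^{-\Delta}$ and taking expectations gives the last claim. \qed

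\appendix
\section{Helper lemmas}

\begin{lemma}\label{lem:help}
Suppose that Assumption~\ref{as:base} holds with $\beta\le1$.
\begin{enumerate}
\item[(a)] For all $v\in\R^d$, $\E e^{\ip{v,\nabla V}}\le e^{\norm v^2/2}$. Moreover, $\E e^{\lambda\rho^2}\le e^{12\lambda d}$ for $0\le\lambda\le\frac1{12}$, and $\norm\rho_{L^q}\lesssim\sqrt{d+q}$.
\item[(b)] {\rm(\cite[Lemma~3.2]{ZAC26})} Let $U$ be a symmetric $3$-tensor with $\norm{U[u]}_\F\le\norm u$ for all $u$, and let $p\sim\cN(0,I)$. For $0<\epsilon<\frac12$, with probability at least $1-\epsilon$ we have $\norm{U[p,p]}\lesssim\sqrt d+\log(1/\epsilon)$. Consequently $\norm{U[p,p]}_{L^q}\lesssim\sqrt d+q$.
\item[(c)] If $u$ is a $C^1$ vector field and $u,\nabla u$ grow at most polynomially, then $\E(\dv_\pi u)^2\le\E\norm u^2+\E\norm{\nabla u}_\F^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), smoothness gives $1=\E e^{V(x)-V(x-v)}\ge e^{-\norm v^2/2}\,\E e^{\ip{v,\nabla V}}$. Averaging over $v\sim\cN(0,I/2)$ gives $\E e^{\norm{\nabla V}^2/4}\le2^{d/2}$, and the same bound holds for $p$. Hence $\E e^{\rho^2/12}\le2^de^{d/4}\le e^d$. The remaining claims follow from Jensen's and Markov's inequalities.

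For (c), let $u$ first be smooth and compactly supported. Since $\nabla\dv_\pi u=\dv_\pi\bigl((\nabla u)^{\mathsf T}\bigr)-Au$, two integrations by parts give
\[
\E(\dv_\pi u)^2=\E\bigl[\tr\bigl((\nabla u)^2\bigr)+\ip{u,Au}\bigr]\,.
\]
The general case follows by truncation and mollification.
\end{proof}

\begin{thebibliography}{BPRSS13}
\small
\bibitem[ALPW22]{ALPW22} C.~Andrieu, A.~Lee, S.~Power, and A.~Q.~Wang. Comparison of Markov chains via weak Poincar\'e inequalities with application to pseudo-marginal MCMC. \emph{Ann.\ Statist.}, 2022.
\bibitem[BBG14]{BBG14} M.~Betancourt, S.~Byrne, and M.~Girolami. Optimizing the integrator step size for Hamiltonian Monte Carlo. arXiv:1411.6669, 2014.
\bibitem[Bou26]{BR26} N.~Bou-Rabee. Persistence pays: square-root condition-number dependence for Metropolis-adjusted kinetic Langevin Monte Carlo with a non-reversibly updated accept/reject uniform. arXiv:2610.35781, 2026.
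\bibitem[BPRSS13]{BPRSS13} A.~Beskos, N.~Pillai, G.~Roberts, J.~M.~Sanz-Serna, and A.~Stuart. Optimal tuning of the hybrid Monte Carlo algorithm. \emph{Bernoulli}, 2013.
\bibitem[BPS04]{BPS04} L.~Breyer, M.~Piccioni, and S.~Scarlatti. Optimal scaling of MALA for nonlinear regression. \emph{Ann.\ Appl.\ Probab.}, 2004.
\bibitem[BR00]{BR00} L.~Breyer and G.~Roberts. From Metropolis to diffusions: Gibbs states and optimal scaling. \emph{Stochastic Process.\ Appl.}, 2000.
\bibitem[BRS09]{BRS09} A.~Beskos, G.~Roberts, and A.~Stuart. Optimal scalings for local Metropolis--Hastings chains on nonproduct targets in high dimensions. \emph{Ann.\ Appl.\ Probab.}, 2009.
\bibitem[CCLZ26]{CCLZ26} F.~Chen, S.~Chewi, J.~Lu, and M.~S.~Zhang. Accelerated high-accuracy sampling from a warm start via the proximal bouncy particle sampler. arXiv:2609.06905, 2026.
\bibitem[CG23]{CG23} Y.~Chen and K.~Gatmiry. When does Metropolized Hamiltonian Monte Carlo provably outperform Metropolis-adjusted Langevin algorithm? arXiv:2304.04724, 2023.
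\bibitem[CLA+21]{CLA21} S.~Chewi, C.~Lu, K.~Ahn, X.~Cheng, T.~Le Gouic, and P.~Rigollet. Optimal dimension dependence of the Metropolis-adjusted Langevin algorithm. \emph{COLT}, 2021.
\bibitem[DSZ26]{DSZ26} P.~Dobson, J.~M.~Sanz-Serna, and K.~C.~Zygalakis. Optimal scaling of MCMC algorithms: the Hamiltonian approach. arXiv:2607.00586, 2026.
\bibitem[GIKP90]{GIKP90} S.~Gupta, A.~Irb\"ack, F.~Karsch, and B.~Petersson. The acceptance probability in the hybrid Monte Carlo method. \emph{Phys.\ Lett.\ B}, 1990.
\bibitem[HNW93]{HNW93} E.~Hairer, S.~N{\o}rsett, and G.~Wanner. \emph{Solving Ordinary Differential Equations I}. Springer, 1993.
\bibitem[Ope26]{Ope26} OpenAI. Subpolynomial query complexity for well-conditioned log-concave sampling. Preprint, 2026.
\bibitem[PST12]{PST12} N.~Pillai, A.~Stuart, and A.~Thi\'ery. Optimal scaling and diffusion limits for the Langevin algorithm in high dimensions. \emph{Ann.\ Appl.\ Probab.}, 2012.
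\bibitem[RGG97]{RGG97} G.~Roberts, A.~Gelman, and W.~Gilks. Weak convergence and optimal scaling of random walk Metropolis algorithms. \emph{Ann.\ Appl.\ Probab.}, 1997.
\bibitem[RR98]{RR98} G.~Roberts and J.~Rosenthal. Optimal scaling of discrete approximations to Langevin diffusions. \emph{J.\ R.\ Stat.\ Soc.\ B}, 1998.
\bibitem[\"UZ00]{UZ00} A.~S.~\"Ust\"unel and M.~Zakai. \emph{Transformation of Measure on Wiener Space}. Springer, 2000.
\bibitem[VK21]{VK21} J.~Vogrinc and W.~Kendall. Counterexamples for optimal scaling of Metropolis--Hastings chains with rough target densities. \emph{Ann.\ Appl.\ Probab.}, 2021.
\bibitem[WSC22]{WSC22} K.~Wu, S.~Schmidler, and Y.~Chen. Minimax mixing time of the Metropolis-adjusted Langevin algorithm for log-concave sampling. \emph{J.\ Mach.\ Learn.\ Res.}, 2022.
\bibitem[YRR20]{YRR20} J.~Yang, G.~Roberts, and J.~Rosenthal. Optimal scaling of random-walk Metropolis algorithms on general target distributions. \emph{Stochastic Process.\ Appl.}, 2020.
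\bibitem[ZAC26]{ZAC26} M.~S.~Zhang, J.~M.~Altschuler, and S.~Chewi. Algorithmic warm starts for Hamiltonian Monte Carlo. arXiv:2603.22741, 2026.
\bibitem[Zha25]{Zha25} M.~S.~Zhang. Analysis of Langevin midpoint methods using an anticipative Girsanov theorem. Preprint, 2025.
\end{thebibliography}

\end{document}
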